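\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
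\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\title[Genus ten curves and self-associated points]{The Moduli Space of Genus Ten Curves and Self-associated Points: Orthogonal Grassmannians and Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperplane cuts a canonical curve of genus ten in $18$ self-associated points of $\PP^8$. We show that a general curve can be recovered from any one of its hyperplane sections, and we use this to present moduli spaces of genus ten curves as quotients of the orthogonal Grassmannian $\OG(9,18)$. We prove that $M_{10}$ is stably rational, and that $M_{10,n}$ is rational for $1\le n\le 9$, where the upper bound is sharp. The moduli space of odd spin curves and the universal theta divisor in genus ten are also stably rational.
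\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A set of $2g-2$ points in $\PP^{g-2}$ is \emph{self-associated} if its coordinate vectors can be scaled so that the rows of the resulting $(g-1)\times(2g-2)$ matrix span a maximal isotropic subspace of $\CC^{2g-2}$. By the residue theorem, a transverse hyperplane section of a canonical curve of genus $g$ has this property. A canonical curve with a hyperplane depends on $4g-4$ moduli, while a self-associated set depends on $\binom{g-1}{2}$. When $g=10$, both numbers equal $36$. In this article we prove that the two moduli spaces are birational, and we apply this to the rationality problem in genus ten.

Severi showed that $M_g$ is unirational for $g\le 10$. Rationality for $g\le6$ is due to Igusa, Katsylo and Shepherd-Barron; see the survey \cite{Ver13}, and \cite{CF07,BCF09} for pointed curves. In genus $7$, $8$ and $9$, Mukai realized the general curve as a linear section of a homogeneous variety, so that $M_g$ is birationally a quotient of a Grassmannian. This construction stops at genus ten, where the general curve lies on no K3 surface (ref. \cite{Muk88}). Logan \cite{Log03} proved that $M_{10,n}$ is unirational for $n\le3$. Farkas and Popa \cite{FP05} proved that its Kodaira dimension is negative for $n\le 9$ and non-negative for $n\ge10$. Our first result decides rationality for every $n\geq1$.

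\begin{theorem}\label{A}\textup{(Theorems \ref{pointed} and \ref{stable})}
The moduli space $M_{10}$ is stably rational. For $n\ge1$, the moduli space $M_{10,n}$ is rational if and only if $n\le 9$.
\end{theorem}

More precisely, $M_{10}\times\Aff^{27}$ is rational. We do not decide whether $M_{10}$ itself is rational.

Farkas and Verra studied the moduli space $S_g^-$ of odd spin curves in \cite{FV14}, and the universal theta divisor $\Theta_g$, which is birational to $M_{g,g-1}/\fS_{g-1}$, in \cite{FV13}. They showed that both are uniruled for $g\le11$ and of general type for $g\ge12$. They obtained unirationality for $g\le8$ and for $g\le9$, respectively. In genus ten we have the following.

\begin{theorem}\label{B}\textup{(Theorems \ref{spin} and \ref{theta})}
Let $V$ be the standard $8$-dimensional representation of $\fS_9$. Then $S_{10}^-$ is birational to $\PP(\wedge^2V)/\fS_9$. The spaces $S_{10}^-$ and $\Theta_{10}$ are stably rational, and in particular unirational.
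\end{theorem}

Both theorems come from one construction, which applies also to non-reduced hyperplane sections. For a partition $\mu$ of $18$, consider the stratum of pairs $(C,[\omega])$, where $\omega$ is a holomorphic differential with zeros of orders $\mu$. The uniruledness of such strata in small genus was studied by Barros \cite{Bar18}. In Section \ref{strata} we attach to $\mu$ an explicit subgroup $G_\mu\subseteq\Or(18)$. For $\mu=(1^{18})$ it is the group of signed permutations.

\begin{theorem}\label{C}\textup{(Theorem \ref{model} and Corollary \ref{points})}
There is a dense open subset $M^\circ\subseteq M_{10}$ over which every stratum is the quotient of an open subset of $\OG(9,18)$ by a free action of $G_\mu/\{\pm1\}$. In particular, a general self-associated set of $18$ points in $\PP^8$ is a hyperplane section of a canonical curve, which is unique up to isomorphism.
\end{theorem}

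Self-associated sets go back to Castelnuovo and Coble; see \cite{DO88,EP00} for their moduli and their relation to canonical curves. Petrakiev \cite{Pet09} showed that general self-associated sets in $\PP^5$ and $\PP^6$ are linear sections of Mukai's varieties, and Stevens \cite{Ste25} studied the smoothability of cones over self-associated sets. The existence of the curve in Theorem \ref{C} can be read off from the surjectivity of the Wahl map \cite{CHM88}. What our applications need is its uniqueness. We deduce this from a vanishing theorem of Wahl \cite{Wah97}, by the order-by-order method used in \cite{Wah97,CDS20} for extending curves to surfaces.

\section{Preliminaries}

This section records the results on canonical curves and on fields of invariants that we use. The ground field is $\CC$.

\subsection{General curves of genus ten}

For a canonical curve $C\subseteq\PP^9$, we write $S=\CC[x_0,\dots,x_9]$ for the coordinate ring of $\PP^9$, $I\subseteq S$ for the ideal of $C$, and $A=S/I$. By Noether's theorem, $A$ is the canonical ring of $C$. It is a Gorenstein domain of dimension two with canonical module $A(1)$, and $\dim I_2=28$.

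\begin{theorem}\label{general}
There is a dense open subset $M^\circ\subseteq M_{10}$ such that every $C\in M^\circ$ satisfies the following.
\begin{enumerate}
\item The group $\Aut(C)$ is trivial, and $I$ is generated by quadrics.
\item The normal bundle of $C$ in $\PP^9$ satisfies $h^0(C,N_C(-1))=10$.
\item We have $H^1(\PP^9,\cI_C^2(3))=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is classical, the second half being Petri's theorem (ref. \cite[Chapter III]{ACGH85}). For a canonical curve of genus $g$, the number $h^0(N_C(-1))-g$ is the corank of the Wahl map $\wedge^2H^0(K_C)\to H^0(3K_C)$ (ref. \cite{Wah87,CDS20}). Ciliberto, Harris and Miranda \cite{CHM88} proved that this map is surjective for a general curve of genus $g=10$ or $g\ge12$, which gives (2). Finally, Wahl \cite{Wah97} proved that a general canonical curve of genus $g\ge 3$ satisfies $H^1(\PP^{g-1},\cI_C^2(k))=0$ for all $k\ge3$, which gives (3).
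\end{proof}

The variety $M^\circ$ carries a universal curve, and hence a Hodge bundle of rank $10$. For a partition $\mu=(m_1,\dots,m_\ell)$ of $18$, let $\cP(\mu)$ be the locus in the projectivized Hodge bundle over $M^\circ$ of pairs $(C,[\omega])$ with $\divi(\omega)=\sum m_ip_i$ for distinct points $p_i$. If it is non-empty, it is smooth of pure dimension
\begin{equation}\label{dim}
\dim\cP(\mu)=18+\ell
\end{equation}
(ref. \cite{KZ03}). The open stratum $\cP(1^{18})$ is birational to $M_{10}\times\PP^9$.

\subsection{Birational quotients}

We write $\sim$ for birational equivalence. If an algebraic group $G$ acts on $X$ and permutes its irreducible components transitively, then $X/G$ denotes a model of the field of invariants. By Rosenlicht's theorem, its general points correspond to the general orbits. We will often use that a dominant and generically injective map of irreducible varieties is birational.

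\begin{lemma}\label{noname}\textup{(No-name lemma, ref. \cite{Dol87})}
Let a finite group $G$ act generically freely on $X$, and let $\mathcal V$ be a $G$-linearized vector bundle of rank $r$ on $X$. Then $\mathcal V/G\sim X/G\times\Aff^r$ and $\PP(\mathcal V)/G\sim X/G\times\PP^{r-1}$.
\end{lemma}

\begin{theorem}\label{miyata}\textup{(ref. \cite{Miy71})}
If a subgroup $G\subseteq\GL(W)$ preserves a complete flag in $W$, then $\CC(W)^G$ is purely transcendental over $\CC$.
\end{theorem}

Adjoining the scalars to $G$, we see that $\PP(W)/G$ is rational under the same hypothesis.

\section{Hyperplane sections of canonical curves}

The goal of this section is Theorem \ref{C}. We first recover a curve from a hyperplane section, and then translate this into a statement about moduli spaces.

\subsection{Recovering the curve}

Let $C\in M^\circ$, and let $H\subseteq\PP^9$ be any hyperplane, not necessarily transverse to $C$. Choose coordinates with $H=\{x_0=0\}$. Set $\bar A=A/x_0A$ and $\partial_i=\partial/\partial x_i$. By the Leibniz rule, each $\partial_i$ induces $S$-linear maps $I\to A$ and $I\to\bar A$ of degree $-1$.

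\begin{lemma}\label{hom}
The space $\Hom_S(I,\bar A)_{-1}$ is spanned by $\partial_0,\dots,\partial_9$, and $\Hom_S(I,\bar A)_{-2}=0$.
\end{lemma}

\begin{proof}
Applying $\Hom_A(I/I^2,-)$ to $0\to A(-1)\xrightarrow{x_0}A\to\bar A\to0$ gives an exact sequence
$$\Hom_S(I,A)_{-1}\longrightarrow\Hom_S(I,\bar A)_{-1}\longrightarrow\Ext^1_A(I/I^2,A)_{-2}.$$
Since $A$ has depth two, the first term is $H^0(N_C(-1))$, of dimension $10$. The $\partial_i$ are linearly independent in it, because $C$ is cut out by quadrics and is not a cone. They therefore form a basis. By graded local duality, the last term $\Ext^1_A(I/I^2,A(1))_{-3}$ is dual to
$$H^1_{\mathfrak m}(I/I^2)_3=\operatorname{coker}\big(I_3\longrightarrow H^0(C,N_C^{*}(3))\big),$$
where $\mathfrak m$ is the irrelevant ideal. This cokernel embeds in $H^1(\PP^9,\cI_C^2(3))=0$. The first assertion follows.

Suppose that $0\neq\phi\in\Hom_S(I,\bar A)_{-2}$. As $I$ is generated by quadrics, the map $\phi\colon I_2\to\bar A_0=\CC$ is non-zero, and its kernel $J$ has dimension $27$. The elements $x_1\phi,\dots,x_9\phi$ of $\Hom_S(I,\bar A)_{-1}$ are linearly independent and vanish on $J$. By the first assertion, the constant vector fields $\partial$ with $\partial q\equiv0 \pmod{x_0}$ for all $q\in J$ form a space of dimension at least $9$. It meets $\langle\partial_1,\dots,\partial_9\rangle$ in dimension at least $8$. So the restrictions $q|_H$, for $q\in J$, are all multiples of the square of one linear form. However, restriction to $H$ is injective on $I_2$, since $C$ is irreducible and non-degenerate. This contradicts $\dim J=27$.
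\end{proof}

\begin{prop}\label{unique}
Let $C\in M^\circ$, and let $C'\subseteq\PP^9$ be any smooth canonical curve with $C'\cap H=C\cap H$ as schemes. Then there is a projective transformation which fixes $H$ pointwise and maps $C'$ onto $C$.
\end{prop}

\begin{proof}
Let $I'$ be the ideal of $C'$. Both curves are arithmetically Cohen--Macaulay, so the ideals $I+(x_0)$ and $I'+(x_0)$ are saturated. Hence they are equal.

Consider a ring endomorphism $\sigma$ of $S$ of the form
\begin{equation}\label{sigma}
\sigma(x_i)=x_i+c_ix_0,\qquad 0\le i\le 9,
\end{equation}
with $c_i\in\CC$, and suppose that $\sigma(I)\subseteq I'+(x_0^k)$ for some $k\ge1$. For $F\in I$, choose $G\in S$ with $\sigma(F)+x_0^kG\in I'$. As $S/I'$ is a domain, $G$ is unique modulo $I'$, so its class $\phi(F)\in\bar A$ is well defined. Since $\sigma$ is the identity modulo $x_0$, the map $\phi$ is $S$-linear. Thus
$$\phi\in\Hom_S(I,\bar A)_{-k}.$$
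If $\phi=0$, then each $G$ lies in $I'+(x_0)$, and so $\sigma(I)\subseteq I'+(x_0^{k+1})$.

We first apply this with $\sigma=\mathrm{id}$ and $k=1$. Lemma \ref{hom} gives $\phi=\sum c_i\partial_i$ for some constants $c_i$, that is,
$$F+x_0\sum_{i=0}^9c_i\,\partial_iF\in I'+(x_0^2)\qquad\text{for all }F\in I.$$
Define $\sigma$ by \eqref{sigma} with these constants. Taylor's formula shows that $\sigma(I)\subseteq I'+(x_0^2)$. We now apply the construction with $k=2$. This time $\phi=0$ by Lemma \ref{hom}, and hence $\sigma(I)\subseteq I'+(x_0^3)$. In degree two this reads $\sigma(I_2)\subseteq I'$. Therefore $\sigma(I)\subseteq I'$.

The linear map $s\colon\CC^{10}\to\CC^{10}$ corresponding to $\sigma$ is the identity on $\{x_0=0\}$, and it sends the cone over $C'$ into the cone over $C$. If $c_0=-1$, then $s$ is a projection onto $\{x_0=0\}$. It would send the irreducible cone over $C'$ into one of the finitely many lines over $C\cap H$, and $C'$ would be a line. So $c_0\ne-1$, the map $s$ is invertible, and $s(C')=C$.
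\end{proof}

\subsection{Strata as quotients of the orthogonal Grassmannian}\label{strata}

\begin{notation}
For a partition $\mu=(m_1,\dots,m_\ell)$ of any integer $m$, set
$$E_\mu=\prod_{i=1}^{\ell}\CC[t_i]/(t_i^{m_i}).$$
For $a\in E_\mu$, let $\rho(a)$ be the sum over $i$ of the coefficient of $t_i^{m_i-1}$ in the $i$-th component of $a$. The symmetric form $\langle a,b\rangle=\rho(ab)$ is non-degenerate. We regard $E_\mu$ also as the subalgebra of multiplication operators in $\End(E_\mu)$, and we define $G_\mu$ to be the normalizer of this subalgebra in the orthogonal group $\Or(E_\mu)$. For $\mu=(1^m)$ this is the group $N_m=\{\pm1\}^m\rtimes\fS_m$ of signed permutations.
\end{notation}

The elements of $G_\mu$ are the isometries of the form $a\mapsto u\,\theta(a)$, with $u\in E_\mu^\times$ and $\theta\in\Aut(E_\mu)$. Given $\theta$, we have $\rho(\theta^{-1}(a))=\rho(wa)$ for a unique unit $w$, and the isometry condition is $u^2=w$. We obtain an exact sequence
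$$1\longrightarrow\{\pm1\}^{\ell}\longrightarrow G_\mu\longrightarrow\Aut(E_\mu)\longrightarrow1 .$$
In particular $\dim G_\mu=m-\ell$.

Now let $m=18$. We denote by $\OG(E_\mu)\simeq\OG(9,18)$ the variety of all $9$-dimensional isotropic subspaces of $E_\mu$. It has two connected components, each smooth and rational of dimension $36$.

Let $(C,[\omega])\in\cP(\mu)$ and $\Gamma=\divi(\omega)=\sum m_ip_i$. The space $L=H^0(\Gamma,K_C|_\Gamma)$ is a free module of rank one over $H^0(\cO_\Gamma)$. It carries the symmetric form
$$\langle\alpha,\beta\rangle_\omega=\sum_{i}\Res_{p_i}\frac{\alpha\beta}{\omega}.$$
A \emph{marking} of $(C,\omega)$ is an isometry $\iota\colon L\to E_\mu$ which carries the subalgebra $H^0(\cO_\Gamma)\subseteq\End(L)$ onto $E_\mu\subseteq\End(E_\mu)$. To construct one, choose local coordinates $t_i$ at $p_i$, write $\omega=w_it_i^{m_i}dt_i$, and send $a_i\,dt_i$ to $a_i/\sqrt{w_i}$. The group $G_\mu$ acts simply transitively on the markings.

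Let $\widetilde\cP(\mu)$ be the space of triples $(C,\omega,\iota)$, where we identify $(C,\omega,\iota)$ with $(C,c^2\omega,c^{-1}\iota)$ for $c\in\CC^*$. The choices above can be made \'etale locally on $\cP(\mu)$. Hence $\widetilde\cP(\mu)\to\cP(\mu)$ is a principal bundle with group $G_\mu/\{\pm1\}$.

The restriction map $H^0(K_C)\to L$ has kernel $\CC\omega$, and its image is isotropic by the residue theorem. Transporting the image by $\iota$, we get a $G_\mu$-equivariant morphism
$$\Psi\colon\widetilde\cP(\mu)\longrightarrow\OG(E_\mu).$$

\begin{theorem}\label{model}
For every partition $\mu$ of $18$, the morphism $\Psi$ is an open immersion. Thus $\cP(\mu)$ is the quotient of an open subset of $\OG(9,18)$ by a free action of $G_\mu/\{\pm1\}$, and each of its components is unirational.
\end{theorem}

\begin{proof}
We may assume that $\cP(\mu)$ is non-empty. By \eqref{dim}, the variety $\widetilde\cP(\mu)$ is smooth of pure dimension $(18+\ell)+(18-\ell)=36$. By Zariski's Main Theorem, it is enough to show that $\Psi$ is injective.

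Suppose that $(C,\omega,\iota)$ and $(C',\omega',\iota')$ have the same image $U$. The markings give isomorphisms
$$H^0(K_C)/\CC\omega\simeq U\simeq H^0(K_{C'})/\CC\omega'.$$
Lift the composite to an isomorphism $H^0(K_C)\simeq H^0(K_{C'})$. Both curves then lie in one $\PP^9$, in which $\omega$ and $\omega'$ define the same hyperplane $H$. Each of $C\cap H$ and $C'\cap H$ is the image of $\Spec E_\mu$ under the linear system $U\subseteq E_\mu$. Proposition \ref{unique} gives an isomorphism $C'\simeq C$ induced by a projective transformation which fixes $H$ pointwise.

We may therefore assume that $C=C'$, that $\omega=\omega'$, and that $\gamma=\iota'\iota^{-1}\in G_\mu$ acts on $U$ by a scalar $c$. Write $\gamma(a)=u\,\theta(a)$. Since $U$ embeds $\Spec E_\mu$, it contains a unit $a_0$, and the ratios $a/a_0$ for $a\in U$ generate the algebra $E_\mu$. These ratios are fixed by $\theta$. So $\theta$ is the identity and $u=c$. As $\gamma$ is an isometry, we get $\gamma=\pm1$. The two triples are thus the same point of $\widetilde\cP(\mu)$.
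\end{proof}

\begin{corollary}\label{points}
We have $M_{10}\times\PP^9\sim\OG(9,18)/N_{18}$. A general self-associated set of $18$ points in $\PP^8$ is a hyperplane section of a smooth canonical curve, unique up to projective transformations fixing $\PP^8$ pointwise.
\end{corollary}

\begin{proof}
Take $\mu=(1^{18})$. The group $N_{18}$ contains reflections, which exchange the components of $\OG(9,18)$. So the image of $\Psi$ is dense. Uniqueness is Proposition \ref{unique}.
\end{proof}

\section{Rationality of moduli spaces of pointed curves}

Nine points on $C$, counted with multiplicity, generally determine a canonical divisor. Under Theorem \ref{model}, its nine remaining points become an orthogonal frame in a $9$-dimensional quadratic space. We begin by finding equivariant linear models for the variety of frames.

\subsection{Orthogonal frames}

Let $W$ be a non-degenerate quadratic space of dimension $m$. A \emph{frame} is an unordered decomposition of $W$ as an orthogonal direct sum of lines. The frames form an irreducible variety $\Fr(W)\simeq\Or(m)/N_m$ of dimension $\binom m2$. Let $\Sym(W)\subseteq\End(W)$ be the space of self-adjoint operators, and let $\fa_F\subseteq\Sym(W)$ be the $m$-dimensional algebra of operators which are diagonal in the frame $F$. If $T\in\Sym(W)$ has distinct eigenvalues, then its eigenlines form a frame $F$, and $\fa_F=\CC[T]$.

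For a partition $\nu$ of $m$, consider the $G_\nu$-equivariant map
$$\pi\colon\Sym(E_\nu)\longrightarrow E_\nu^*,\qquad \pi(T)(a)=\tr(T\circ a).$$
The next lemma is modelled on Chevalley's proof that the variety of maximal tori is rational (ref. \cite{Che54}).

\begin{lemma}\label{frames}
Let $\tau\in E_\nu^*$ be a functional which is not a multiple of $\pi(\mathrm{id})$, and set $W_\tau=\pi^{-1}(\CC\tau)$. Then $F\mapsto\fa_F\cap W_\tau$ defines a birational map
$$\Fr(E_\nu)\dashrightarrow\PP(W_\tau).$$
It is equivariant for the stabilizer in $G_\nu$ of the line $\CC\tau$.
\end{lemma}

\begin{proof}
We first show that $\pi\colon\fa_F\to E_\nu^*$ is an isomorphism for general $F$. The condition that $\pi(\mathrm{id}),\pi(T),\dots,\pi(T^{m-1})$ be linearly independent is open in $T\in\Sym(E_\nu)$, so it suffices to find one $T$ which satisfies it. On a factor $\CC[t]/(t^k)$, define $J$ by $J(1)=0$ and $J(t^i)=t^{i-1}$ for $0<i<k$. This operator is self-adjoint, and
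$$\tr(J^i\circ t^j)=(k-i)\,\delta_{ij}\qquad\text{for }0\le i,j<k .$$
Let $J_i$ be this operator on the $i$-th factor of $E_\nu$, and take $T=\bigoplus_i(c_i+J_i)$ with distinct constants $c_i$. Then $\CC[T]=\prod_i\CC[J_i]$ has dimension $m$, and the trace pairs it perfectly with $E_\nu$, as required.

In particular $\pi$ is surjective, and $\dim\PP(W_\tau)=\binom{m+1}{2}-m=\dim\Fr(E_\nu)$. For general $F$, the space $\fa_F\cap W_\tau$ is spanned by the unique $T_F\in\fa_F$ with $\pi(T_F)=\tau$.

The eigenvalues $\lambda_1,\dots,\lambda_m$ of $T_F$ are rational functions on the variety $\Or(m)/\{\pm1\}^m$ of ordered frames. This variety is irreducible, and the action of $\fS_m$ on it permutes the $\lambda_i$. If two of them were identically equal, then all of them would be. Then $T_F$ would be a scalar, contrary to the assumption on $\tau$. So for general $F$ the operator $T_F$ has distinct eigenvalues, and it determines $F$. The map is thus generically injective, and hence birational. Its equivariance follows from that of $\pi$.
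\end{proof}

\subsection{Curves with at most nine marked points}

Fix $1\le n\le9$, and consider the partition $\nu=(10-n,1^{n-1})$ of $9$. Let $G'_\nu\subseteq G_\nu$ be the subgroup preserving each of the $n$ factors of $E_\nu$.

\begin{prop}\label{pointedmodel}
We have $M_{10,n}\sim\Fr(E_\nu)/G'_\nu$. Moreover $\Theta_{10}\sim\Fr(\CC^9)/N_9$, and $N_9/\{\pm1\}$ acts generically freely on $\Fr(\CC^9)$.
\end{prop}

\begin{proof}
For a pointed curve $(C,p_1,\dots,p_n)$, set $D=(10-n)p_1+p_2+\dots+p_n$. If the pointed curve is general, then $p_1$ is not a Weierstrass point and $h^0(K_C-D)=1$. So there is a unique $[\omega]$ with $\divi(\omega)=D+D'$, where $D'$ is effective of degree $9$.

The points $p_i$ are among the zeros of $\omega$. Hence the pairs $(C,[\omega])$ which arise in this way form a family of dimension $\dim M_{10,n}=27+n$. By \eqref{dim}, the general such $\omega$ has at least $n+9$ distinct zeros. Therefore $D'$ is reduced and disjoint from $D$.

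Let $\mu=(\nu,1^9)$, so that $E_\mu$ is the orthogonal sum $E_\nu\oplus\CC^9$. The subgroup of $G_\mu$ fixing each of the first $n$ points of $\Spec E_\mu$ is $G'_\nu\times N_9$. Thus $\widetilde\cP(\mu)/(G'_\nu\times N_9)$ parameterizes the tuples $(C,p_1,\dots,p_n,[\omega])$ with $C\in M^\circ$ and $\divi(\omega)=D+D'$, where $D'$ is reduced and disjoint from $D$.

If $U\subseteq E_\nu\oplus\CC^9$ is the isotropic subspace attached to such a tuple, then
$$U\cap\CC^9\simeq H^0(K_C-D)/\CC\omega,\qquad U\cap E_\nu\simeq H^0(K_C-D')/\CC\omega .$$
By Riemann--Roch, $h^0(K_C-D')=h^0(D)=h^0(K_C-D)$. So $h^0(K_C-D)=1$ exactly when $U$ is the graph of an isomorphism $\CC^9\to E_\nu$. The open set of tuples with this property maps injectively and dominantly to $M_{10,n}$.

The graph of an isomorphism is isotropic if and only if the isomorphism multiplies the quadratic form by $-1$. Giving such an isomorphism up to $N_9$ is the same as giving the images of the coordinate axes, which form a frame of $E_\nu$. The first assertion now follows from Theorem \ref{model}.

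For $n=9$ we have $G'_\nu=\{\pm1\}^9$, and the identification is equivariant for $N_9/G'_\nu=\fS_9$. This gives the description of $\Theta_{10}$. If $\gamma\in N_9$ fixes a general frame, then some element $(\gamma,\gamma')\in N_9\times N_9$ fixes a point in the image of $\Psi$. So $\gamma=\pm1$ by Theorem \ref{model}.
\end{proof}

\begin{theorem}\label{pointed}
For $n\ge1$, the moduli space $M_{10,n}$ is rational if and only if $n\le9$.
\end{theorem}

\begin{proof}
For $n\ge10$, the Kodaira dimension of $M_{10,n}$ is non-negative by \cite{FP05}, so it is not rational.

Let $1\le n\le9$. The functional $\pi(\mathrm{id})$ on $E_\nu$ is the sum of the constant terms of the $n$ components, weighted by the parts of $\nu$. If $n\ge2$, let $\tau(a)$ be the constant term of the first component of $a$. If $n=1$, let $\tau(a)$ be the coefficient of $t_1$ in $a\in\CC[t_1]/(t_1^9)$. In both cases $\tau$ is not a multiple of $\pi(\mathrm{id})$, and $G'_\nu$ preserves the line $\CC\tau$. Proposition \ref{pointedmodel} and Lemma \ref{frames} give
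$$M_{10,n}\sim\PP(W_\tau)/G'_\nu .$$
The group $G'_\nu$ preserves every ideal of $E_\nu$, and hence a complete flag in $E_\nu$. It therefore preserves a complete flag in $\End(E_\nu)$, and also in the subrepresentation $W_\tau$. The quotient is rational by Theorem \ref{miyata}.
\end{proof}

\section{Stable rationality in genus ten}

We now turn to the cases in which no zero of the differential is distinguished. The main tool is the familiar fact that a skew-symmetric matrix of odd size has a kernel.

\subsection{Odd spin curves}

\begin{theorem}\label{spin}
Let $V$ be the standard representation of $\fS_9$. Then $S_{10}^-\sim\PP(\wedge^2V)/\fS_9$, and $S_{10}^-\times\PP^7$ is rational.
\end{theorem}

\begin{proof}
The space $S^-_{10}$ is irreducible of dimension $27$, and its general point $(C,\eta)$ has $h^0(\eta)=1$ (ref. \cite{FV14}). Let $D$ be the unique divisor in $|\eta|$. Then $2D$ is canonical, and $D$ is reduced by \eqref{dim}. So $S_{10}^-$ is birational to the open subset of $\cP(2^9)$ on which $\divi(\omega)=2D$ with $h^0(D)=1$.

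For $\mu=(2^9)$, write $E_\mu=E'\oplus E''$, where $E'$ is spanned by the nine primitive idempotents and $E''$ by $t_1,\dots,t_9$. These are isotropic subspaces in duality. The group $G_\mu=\Gm^9\rtimes\fS_9$ acts on $E''$ by monomial matrices, and dually on $E'$. For the subspace $U$ attached to $(C,\omega)$, we have
$$U\cap E''\simeq H^0(K_C-D)/\CC\omega .$$
Thus $h^0(D)=1$ exactly when $U$ is the graph of a map $E'\to E''$. The isotropic graphs are those given by skew-symmetric matrices. By Theorem \ref{model},
$$S_{10}^-\sim\wedge^2\CC^9/(\Gm^9\rtimes\fS_9).$$

The kernel of a general skew-symmetric $9\times9$ matrix is spanned by a vector with no zero coordinate. The group acts transitively on the lines spanned by such vectors, and the stabilizer of the line through $(1,\dots,1)$ is $\Gm\times\fS_9$. The skew-symmetric matrices killing this vector form the representation $\wedge^2V$, on which $\Gm$ acts with weight two. Hence $S^-_{10}\sim\PP(\wedge^2V)/\fS_9$.

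The group $\fS_9$ acts faithfully on both $\PP(\wedge^2V)$ and $\PP(V)$. Applying Lemma \ref{noname} to the two projections of their product, we get
$$S_{10}^-\times\PP^7\sim\big(\PP(\wedge^2V)\times\PP(V)\big)/\fS_9\sim\PP(V)/\fS_9\times\PP^{27}.$$
The quotient $\PP(V)/\fS_9=\PP(2,3,\dots,9)$ is rational.
\end{proof}

\subsection{The universal theta divisor and $M_{10}$}

Both remaining spaces are stably birational to the following quotient, in which $N_9$ acts by conjugation.

\begin{lemma}\label{sym}
The quotient $\Sym(\CC^9)/N_9$ is rational.
\end{lemma}

\begin{proof}
For a symmetric matrix $T$, let $d$ be its diagonal part and set $c=[d,T]$. The matrix $c$ is skew-symmetric, with entries $(T_{ii}-T_{jj})T_{ij}$. So $T\mapsto(d,c)$ is an equivariant birational map to $\CC^9\times\wedge^2\CC^9$. The map $(d,c)\mapsto\ker c$ identifies the target birationally with the vector bundle over $\PP^8$ whose fiber at $[v]$ is $\{(d,c):cv=0\}$. This bundle is linearized for $N_9/\{\pm1\}$, which acts faithfully on $\PP^8$. The invariants of $N_9$ on $\CC^9$ are the symmetric functions in the squares of the coordinates, so $\PP^8/N_9=\PP(1,2,\dots,9)$. We conclude by Lemma \ref{noname}.
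\end{proof}

\begin{theorem}\label{theta}
The variety $\Theta_{10}\times\Aff^9$ is rational.
\end{theorem}

\begin{proof}
The spaces $\fa_F$ form a vector bundle of rank $9$ on $\Fr(\CC^9)$, linearized for $N_9/\{\pm1\}$. Its total space is equivariantly birational to $\Sym(\CC^9)$. By Proposition \ref{pointedmodel} and Lemma \ref{noname}, we have $\Theta_{10}\times\Aff^9\sim\Sym(\CC^9)/N_9$. Now apply Lemma \ref{sym}.
\end{proof}

\begin{theorem}\label{stable}
We have
$$M_{10}\times\Aff^{27}\sim(S^2\CC^9)^{\oplus3}/\GL(9),$$
and this variety is rational.
\end{theorem}

\begin{proof}
Let $\fa\subseteq\Sym(\CC^{18})$ be the space of diagonal matrices. A general symmetric matrix is orthogonally conjugate to an element of $\fa$, by a transformation which is unique up to $N_{18}$. The group $N_{18}/\{\pm1\}$ acts generically freely on $\OG(9,18)$ by Theorem \ref{model}. Corollary \ref{points} and Lemma \ref{noname} therefore give
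$$M_{10}\times\Aff^{27}\sim\big(\OG(9,18)\times\fa\big)/N_{18}\sim\big(\OG(9,18)\times\Sym(\CC^{18})\big)/\Or(18).$$

To a pair $(U,T)$ we attach three symmetric forms on $U$, namely
$$b_k(u,u')=\langle u,T^ku'\rangle,\qquad k=1,2,3 .$$
Consider the map $U\oplus U\to\CC^{18}$ given by $(u,v)\mapsto u+Tv$. It pulls back the forms $\langle\cdot,\cdot\rangle$ and $\langle T\cdot,\cdot\rangle$ to
$$\begin{pmatrix}0&b_1\\ b_1&b_2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}b_1&b_2\\ b_2&b_3\end{pmatrix}.$$
For a general pair, $b_1$ is non-degenerate. The first matrix is then invertible, so the map is an isomorphism. It follows that $(b_1,b_2,b_3)$ determines $(U,T)$ up to $\Or(18)$.

Conversely, take any triple of symmetric forms on $\CC^9$ with $b_1$ non-degenerate. The first matrix defines a non-degenerate form on $\CC^9\oplus\CC^9$ for which the first summand is isotropic. The second defines a self-adjoint operator $T$, and comparing the two matrices shows that $T(u,0)=(0,u)$. So the triple arises from the construction. This proves the stated birational equivalence.

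Finally, bring $b_1$ to standard form and diagonalize $b_2$. Together with Lemma \ref{noname}, this yields
$$(S^2\CC^9)^{\oplus3}/\GL(9)\sim\big(\CC^9\times\Sym(\CC^9)\big)/N_9\sim\Sym(\CC^9)/N_9\times\Aff^9 ,$$
where the factor $\CC^9$ is the space of diagonal matrices. The last variety is rational by Lemma \ref{sym}.
\end{proof}

\end{document}
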